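# One-relator groups are built from free groups by cyclic extensions and directed unions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every one-relator group can be obtained from free groups by transfinitely iterating two operations: directed unions and extensions with cyclic quotient. Consequently, every countable one-relator group has the Haagerup property, is weakly amenable with constant 1, and has a full C\*-algebra with the lifting property. The group algebra of a torsion-free one-relator group has a universal division ring of fractions. These results answer Problem 21.30 of the Kourovka Notebook and a question of Fournier-Facio and Willett.

## 1. Introduction

Brodskiĭ [Br] proved that torsion-free one-relator groups lie in the smallest non-trivial quasivariety closed under extensions. Boß [Bo] recently showed that some locally indicable groups lie outside this quasivariety. Her examples embed in their own commutator subgroups. So Brodskiĭ's theorem says more than local indicability, and one may ask how little is really needed to build a one-relator group.

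Let $\mathcal C$ be the smallest class of groups that contains the free groups and has the following closure properties.

- **(U)** A directed union of subgroups in the class is in the class.
- **(Z)** If $N\trianglelefteq G$ is in the class and $G/N\cong\mathbb Z$, then $G$ is in the class.

Define $\mathcal C^+$ in the same way, allowing all cyclic quotients in (Z).

**Theorem A.** *Every torsion-free one-relator group lies in $\mathcal C$, and every one-relator group lies in $\mathcal C^+$. If $H_0,H_1,\dots$ are finitely generated subgroups of a one-relator group and $H_{n+1}\le [H_n,H_n]$ for all $n$, then $H_n$ is free for all large $n$.*

Neither (U) nor finite generation can be omitted. Indeed, the Baumslag–Gersten group $\langle a,t\mid a^{a^t}=a^2\rangle$ has a non-trivial perfect commutator subgroup.

**Corollary B.** *Let $G$ be a countable one-relator group.*

1. *$G$ has the Haagerup property: it admits a metrically proper isometric action on a Hilbert space.*
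2. *$G$ is weakly amenable with Cowling–Haagerup constant $1$.*
3. *The full C\*-algebra $C^*(G)$ has the lifting property.*
4. *If $G$ is torsion-free, then $G$ is a Lewin group. In particular, for every division ring $E$, the ring $E[G]$ has a universal division ring of fractions, which is Hughes-free.*

Part 1 answers the "well-known question" [Ko, Problem 21.30]. Part 3 answers [FW, Question 1.4]. To my knowledge, parts 2 and 4 were also open.

The torsion-free case of Theorem A comes from a theorem on one-relator products. For a finitely generated group $H$, let $D(H)$ be the intersection of the kernels of all homomorphisms $H\to\mathbb Z$. A **chain** in a group is a sequence of finitely generated subgroups $(H_n)_{n\ge0}$ with $H_{n+1}\le D(H_n)$. Let $\mathcal W$ be the class of groups in which every chain has trivial intersection.

Call a non-empty class of groups **closed** if it is closed under isomorphisms, subgroups, free products, (U) and (Z). Such a class contains all free groups. We shall see that $\mathcal C\subseteq\mathcal W$ and that both classes are closed.

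**Theorem C.** *Let $\mathcal X\subseteq\mathcal W$ be a closed class, and let $A,B\in\mathcal X$. Suppose that $w\in A*B$ is cyclically reduced of length at least $2$ and is not a proper power. Then $(A*B)/\langle\!\langle w\rangle\!\rangle\in\mathcal X$.*

By iteration, $\mathcal C$ contains every group with a finite reducible presentation without proper powers, in Howie's sense. It also contains the fundamental group of every finite graph of groups with vertex groups in $\mathcal C$ and cyclic edge groups. The conclusions of Corollary B hold for all countable groups in $\mathcal C$.

### Previous results

One-relator groups with torsion are virtually special by Wise [Wi], and virtually free-by-cyclic by Kielak and Linton [KL]. The recent preprints [O1, O2] extend these conclusions to finitely generated one-relator groups without Baumslag–Solitar subgroups. Parts 1–3 of Corollary B follow for those groups. This route cannot cover all one-relator groups, since some of them are not residually finite.

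Some further cases were known, including the Haagerup property for Baumslag–Solitar groups [GJ], and the lifting property for these and for the Baumslag–Gersten group [FW].

Son [So], building on Poulin and Wróbel [PW], recently proved that all one-relator groups are sofic. His proof uses measurable cocycles that satisfy the relator outside a set of small measure. Theorem A strengthens that result, since soficity is preserved by directed unions and by extensions with amenable quotient [ES].

Lewin and Lewin [LL] embedded the group algebra of a torsion-free one-relator group in a division ring. Hughes-free embeddings exist over fields of characteristic zero [JL], and the Lewin–Lewin ring is Hughes-free whenever a Hughes-free embedding exists [FS]. Corollary B therefore shows that the Lewin–Lewin ring is universal.

### The method

For Theorem C we use only standard facts about free products and covering spaces, together with the Brodskiĭ–Howie theorem (Theorem 3.1 below). The use of cyclic covers to shorten a relator goes back to Magnus, and its topological form is due to Howie [H1, H2, H3]. The transfinite viewpoint is Brodskiĭ's, and the chain condition was suggested by Boß's obstruction.

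The difficulty is that a cyclic cover which simplifies $A$ may leave the relator unchanged and create infinitely many copies of $B$. Simplifying these copies then creates more copies of $A$. The new idea is to prove a stronger statement about rectangular *grids* of one-relator products. In a grid, the copies of a factor can be simplified simultaneously, and two transfinite inductions show that the process terminates.

## 2. Chains and ranks

If $H$ is finitely generated, then $H/D(H)$ is free abelian of finite rank. For every homomorphism $f$ we have $f(D(H))\le D(f(H))$. Hence the image of a chain is a chain.

**Lemma 2.1.** *A group lies in $\mathcal C$ if and only if each of its chains has a free term. The classes $\mathcal C$ and $\mathcal W$ are closed, $\mathcal C\subseteq\mathcal W$, and all groups in $\mathcal W$ are locally indicable.*

*Proof.* Let $\mathcal C'$ be the class of groups in which each chain has a free term. Both $\mathcal C'$ and $\mathcal W$ are closed under subgroups. They are closed under (U) because $H_0$ is finitely generated, and under (Z) because $H_1\le N$. Thus $\mathcal C\subseteq\mathcal C'$.

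If $G\notin\mathcal C$, then by (U) some finitely generated $H_0\le G$ is not in $\mathcal C$. By (Z), neither is $D(H_0)$. Repeating this gives a chain with no term in $\mathcal C$. Hence $\mathcal C=\mathcal C'$.

A chain in a free group $F$ satisfies $H_n\le F^{(n)}$, because the factors of the derived series are free abelian. So free groups lie in $\mathcal W$, and therefore $\mathcal C\subseteq\mathcal W$. Groups in $\mathcal W$ are locally indicable, since a finitely generated subgroup with $D(H)=H$ gives a constant chain.

It remains to treat a free product $G=A*B$. Let $(H_n)$ be a chain in $G$. The retraction $\rho_A:G\to A$ is injective on every conjugate of $A$, and likewise for $B$.

If $A,B\in\mathcal C$, then $\rho_A(H_n)$ and $\rho_B(H_n)$ are free for large $n$. By Kurosh's theorem, $H_n$ is then free.

Now let $A,B\in\mathcal W$, and suppose that $1\ne g\in\bigcap_n H_n$. Let $T$ be the Bass–Serre tree. The retractions show that $\bigcap_n H_n$ meets every vertex stabiliser trivially, so $g$ has an axis in $T$. At each vertex $v$ of the axis, a unique element $s_v\ne1$ takes the incoming edge to the outgoing edge, and $s_v$ fixes $v$. There are finitely many such vertices modulo $\langle g\rangle$, so some $H_n$ contains no $s_v$.

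The axis then projects to a path without backtracking in the graph $H_n\backslash T$. Thus $g$ survives under the natural homomorphism $H_n\to\pi_1(H_n\backslash T)$. The image of $(H_m)_{m\ge n}$ is a chain in a free group with non-trivial intersection, a contradiction. ∎

We next turn the condition defining $\mathcal W$ into an induction principle. Fix $A\in\mathcal W$ and a tuple $\mathbf a=(a_1,\dots,a_k)$ of non-trivial elements of $A$.

A **marked subgroup** $(H,I)$ consists of a finitely generated subgroup $H\le A$ and a finite family $(\mathbf a_i)_{i\in I}$ of tuples in $H^k$, each of the form $g\mathbf a g^{-1}$ with $g\in A$. Repetitions are allowed, and we identify families that differ by re-indexing.

Let $\phi:H\to\mathbb Z$ be an epimorphism. A **$\phi$-child** of $(H,I)$ is a marked subgroup $(H',I')$ such that $H'\le\ker\phi$ and each of its tuples is $H$-conjugate to a tuple of $(H,I)$.

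**Lemma 2.2.** *One can assign an ordinal, called its rank, to each marked subgroup so that the following holds. If $I\ne\emptyset$, there is an epimorphism $\phi:H\to\mathbb Z$ for which all $\phi$-children of $(H,I)$ have smaller rank than $(H,I)$.*

We call such a $\phi$ **reducing**.

*Proof.* Define sets $R_\alpha$ recursively. A marked subgroup $(H,I)$ belongs to $R_\alpha$ if $I=\emptyset$, or if for some epimorphism $\phi:H\to\mathbb Z$ all its $\phi$-children belong to $\bigcup_{\beta<\alpha}R_\beta$. Its rank is the least such $\alpha$. Call it *bad* if it belongs to no $R_\alpha$. We must show that there are no bad marked subgroups.

A bad $(H,I)$ has $I\neq\emptyset$ and has a bad $\phi$-child for every epimorphism $\phi:H\to\mathbb Z$. Take a basis of $\operatorname{Hom}(H,\mathbb Z)$. Pass successively to bad children for the restrictions of the basis elements, skipping zero restrictions and rescaling the others to be onto. We obtain a bad $(H',I')$ with $H'\le D(H)$ whose tuples are $H$-conjugate to tuples of $(H,I)$.

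Iterating gives bad marked subgroups $(H_n,I_n)$ for which $(H_n)$ is a chain. The sets $I_n$ are finite and non-empty. By König's lemma, we can choose one tuple at each stage so that their first entries $s_n\in H_n$ satisfy $s_{n+1}=h_n^{-1}s_nh_n$ for some $h_n\in H_n$.

Put $c_n=h_0\cdots h_{n-1}$. Since $D(H_n)$ is normal in $H_n$, the subgroups $c_nH_nc_n^{-1}$ form a chain. All of them contain $s_0\ne1$, contradicting $A\in\mathcal W$. ∎

## 3. Elementary extensions

Throughout Sections 3 and 4, $\mathcal X\subseteq\mathcal W$ is a fixed closed class.

A *complex* is a 2-complex whose 2-cells are attached along edge loops. It may be infinite or disconnected. We say that it lies in $\mathcal X$, or is locally indicable, if this holds for the fundamental group of each component. A subcomplex is **injective** if its inclusion is $\pi_1$-injective at every base vertex.

The closure properties of $\mathcal X$ give three facts.

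- Attaching edges to a complex in $\mathcal X$ gives a complex in $\mathcal X$.
- A directed union of complexes in $\mathcal X$, with injective inclusions, lies in $\mathcal X$.
- Let $\widehat Y\to Y$ be the possibly disconnected $\mathbb Z$-cover associated with a class in $H^1(Y;\mathbb Z)$. Then $Y\in\mathcal X$ if and only if $\widehat Y\in\mathcal X$.

**Theorem 3.1** (Brodskiĭ [Br]; Howie [H1, Theorem 4.3], [H2, Theorem 4.2]). *Let $A,B$ be locally indicable, and let $w\in A*B$ be cyclically reduced of length at least $2$. Then $A$ and $B$ embed naturally in $(A*B)/\langle\!\langle w\rangle\!\rangle$. If $w$ is not a proper power, this group is locally indicable.*

Let $Y=X\cup e\cup\alpha$ be obtained from $X$ by attaching an edge $e$ and then a 2-cell $\alpha$. Write
$$\partial\alpha=e^{\epsilon_1}p_1\cdots e^{\epsilon_n}p_n,\qquad n\ge1,\quad \epsilon_l=\pm1,$$
where the $p_l$ are possibly constant paths in $X$ and indices are read modulo $n$. We call $Y$ an **elementary extension of $X$ of length $n$** if:

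- **(E1)** whenever $\epsilon_{l+1}=-\epsilon_l$, the loop $p_l$ is essential in $X$;
- **(E2)** $\partial\alpha$ does not represent a proper power in $\pi_1(X\cup e)$.

Given (E1), the normal form theorem for free products shows that (E2) holds exactly when the cyclic sequence $(\epsilon_l,[p_l])_l$ has no non-trivial rotational symmetry. Here $[p_l]$ is the homotopy class in $X$ relative to the endpoints.

There are two cases.

- If $e$ joins different components, with groups $A$ and $B$, the new group is $(A*B)/\langle\!\langle w\rangle\!\rangle$, with $w$ cyclically reduced of length $n$.
- Otherwise the new group is $(A*\langle t\rangle)/\langle\!\langle w\rangle\!\rangle$, where
$$w=t^{\epsilon_1}g_1\cdots t^{\epsilon_n}g_n,\qquad g_l\in A,\qquad g_l\ne1\ \text{ if }\epsilon_{l+1}=-\epsilon_l.\tag{1}$$

In both cases $w$ is not a proper power.

**Lemma 3.2.** *Let $Y=X\cup e\cup\alpha$ be an elementary extension.*

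*(a) If $X$ is locally indicable, then so is $Y$, and $X\subseteq Y$ is injective.*

*(b) If $X$ is an injective subcomplex of $X'$, then attaching $e$ and $\alpha$ to $X'$ is an elementary extension of the same length.*

*Proof.* Part (a) is Theorem 3.1, apart from the trivial case $w=t^{\pm1}$. For (b), two paths in $X$ are homotopic relative to their endpoints in $X'$ exactly when they are so in $X$. Hence (E1) and the symmetry criterion are unaffected. ∎

Consider the following statements, for $k\ge1$.

- **E(k):** Every elementary extension of length at most $k$ of a complex in $\mathcal X$ lies in $\mathcal X$.
- **P(k):** The conclusion of Theorem C holds for all $A,B\in\mathcal X$ whenever $w$ has length at most $2k$.

E(1) is true, since an extension of length $1$ collapses onto $X$. We shall prove
$$\mathrm E(k)\ \Longrightarrow\ \mathrm P(k)\ \Longrightarrow\ \mathrm E(k+1).\tag{2}$$
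The second implication is the easier one.

**Lemma 3.3.** *P(k) implies E(k+1).*

*Proof.* Consider an elementary extension of length $n$, where $2\le n\le k+1\le 2k$. If $e$ joins different components, P(k) applies directly. Otherwise the new group is $G=(A*\langle t\rangle)/\langle\!\langle w\rangle\!\rangle$, with $A\in\mathcal X$ and $w$ as in (1).

Suppose that two cyclically consecutive signs agree. After inverting and rotating $w$, we may assume $\epsilon_1=\epsilon_2=1$. Replacing the generator $t$ by $tg_1$ preserves the form (1) and makes $g_1=1$. Since $w$ is not a proper power, it is not $t^n$. Its cyclically reduced length in $A*\langle t\rangle$ is therefore between $2$ and $2(n-1)\le 2k$, and P(k) applies.

Otherwise the signs alternate, and we may write
$$w=a_1tb_1t^{-1}\cdots a_htb_ht^{-1},\qquad h=n/2\le k,\qquad a_l,b_l\in A\setminus\{1\}.$$
Let $N$ be the kernel of the $t$-exponent map $G\to\mathbb Z$. It is the quotient of the free product of copies $A_\nu$ of $A$, for $\nu\in\mathbb Z$, by the relators
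$$w_\nu=a_1^{(\nu)}b_1^{(\nu+1)}\cdots a_h^{(\nu)}b_h^{(\nu+1)}.$$

Put $N_{r,s}=(A_r*\cdots*A_s)/\langle\!\langle w_r,\dots,w_{s-1}\rangle\!\rangle$. We show by induction on $s-r$ that $N_{r,s}\in\mathcal X$ and that the groups belonging to subintervals embed in it. For $r<s$, the group $N_{r,s}$ is a one-relator product of $N_{r,s-1}$ and $A_s$, and also of $A_r$ and $N_{r+1,s}$. By the inductive embeddings, in each case the relator is cyclically reduced of length $2h$ and is not a proper power. So P(k) and Theorem 3.1 complete the induction.

Thus $N\in\mathcal X$ by (U), and $G\in\mathcal X$ by (Z). ∎

The next lemma is a form of the Magnus–Howie cyclic covering argument.

**Lemma 3.4.** *Assume E(k). Let $Y=X\cup e\cup\alpha$ be an elementary extension of length at most $2k$, with $X\in\mathcal X$. Suppose that in some $\mathbb Z$-cover $\widehat Y\to Y$, the boundary of a lift of $\alpha$ traverses two different lifts of $e$. Then $Y\in\mathcal X$.*

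*Proof.* Let $\widehat X$ be the preimage of $X$. Number the lifts $e_\nu,\alpha_\nu$ equivariantly, so that the least and greatest lifts of $e$ in $\partial\alpha_\nu$ are $e_\nu$ and $e_{\nu+d}$. By hypothesis $d\ge1$. For $r\le s$ put
$$Z_{r,s}=\widehat X\ \cup\bigcup_{r\le\nu<s+d}e_\nu\ \cup\bigcup_{r\le\nu<s}\alpha_\nu .$$
Each $Z_{s,s}$ is obtained from $\widehat X$ by attaching edges, so it lies in $\mathcal X$.

We claim that $Z_{s,s+1}$ is an elementary extension both of $Z_{s,s}$, with new edge $e_{s+d}$, and of $Z_{s+1,s+1}$, with new edge $e_s$.

For (E1), consider a loop between consecutive, oppositely directed traversals of the new edge. It projects to a cyclic subpath of $\partial\alpha$. This subpath is either a single essential loop $p_l$ or a reduced path involving $e$. In both cases it is essential in $X\cup e$, so the original loop is essential. For (E2), an expression of $\partial\alpha_s$ as a proper power would project to such an expression for $\partial\alpha$ in $\pi_1(X\cup e)$. This proves the claim.

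The lengths of these two extensions are independent of $s$, and their sum is at most $2k$. So one of them is at most $k$.

We now show by induction on $s-r$ that $Z_{r,s}\in\mathcal X$ and that $Z_{r',s'}\subseteq Z_{r,s}$ is injective whenever $r\le r'\le s'\le s$. Let $r<s$. By induction, the inclusions $Z_{s-1,s-1}\subseteq Z_{r,s-1}$ and $Z_{r+1,r+1}\subseteq Z_{r+1,s}$ are injective. By Lemma 3.2(b), $Z_{r,s}$ is an elementary extension of both $Z_{r,s-1}$ and $Z_{r+1,s}$. One of these extensions has length at most $k$, so $Z_{r,s}\in\mathcal X$. Both inclusions are injective by Lemma 3.2(a).

Taking the directed union gives $\widehat Y\in\mathcal X$, and hence $Y\in\mathcal X$. ∎

## 4. Grids: E(k) implies P(k)

Assume E(k) throughout this section. Fix $A,B\in\mathcal X$ and a cyclically reduced word
$$w=a_1b_1\cdots a_kb_k$$
that is not a proper power. It suffices to treat words of length exactly $2k$, because E(k) implies E(h) for $h\le k$.

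Put $\mathbf a=(a_1,\dots,a_k)$ and $\mathbf b=(b_1,\dots,b_k)$. Marked subgroups of $A$ and of $B$ refer to these tuples.

### 4.1 Links

A $k$-tuple $\mathbf u$ in a group has **type $\mathbf a$** if its entries are non-trivial and $u_l=u_{l'}$ exactly when $a_l=a_{l'}$. Type $\mathbf b$ is defined similarly. Types are preserved by conjugation and by injective homomorphisms.

Let $x,y$ be vertices of a complex $X$. Let $\mathbf u\in\pi_1(X,x)^k$ have type $\mathbf a$, and let $\mathbf v\in\pi_1(X,y)^k$ have type $\mathbf b$. A **link** from $\mathbf u$ to $\mathbf v$ consists of a new edge $e$ from $x$ to $y$ and a 2-cell attached along
$$u_1\,e\,v_1\,e^{-1}\cdots u_k\,e\,v_k\,e^{-1},$$
using any edge loops that represent the entries. Since $w$ is not a proper power, attaching a link is an elementary extension of length $2k$. Distinct links always have distinct new edges.

**Lemma 4.1.** *Let $Y$ be obtained from a locally indicable complex $X$ by attaching a family of links.*

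*(a) $Y$ is locally indicable, and $X\subseteq Y$ is injective.*

*(b) Let $Y'$ consist of an injective subcomplex $X'\subseteq X$ together with some of the links whose loops lie in $X'$. Then $Y'\subseteq Y$ is injective.*

*Proof.* For (a), attach the links one at a time and use Lemma 3.2. For infinite families, take a directed union.

For (b), the subcomplex $X'=X\cap Y'$ is injective in $X$, and by (a) it is injective in $Y'$. So $X\cup Y'$ is a graph of spaces with $\pi_1$-injective edge maps. Hence $X$ and $Y'$ are injective in it. Finally, $X\cup Y'$ is locally indicable, and (a) applies to the attachment of the remaining links. ∎

For $\chi\in H^1(X;\mathbb Z)$, write $\chi(\mathbf u)=\sum_l\chi(u_l)$. We use the same notation for homomorphisms to $\mathbb Z$. Given a link from $\mathbf u$ to $\mathbf v$, we say that

- $\chi$ **balances** the link if $\chi(\mathbf u)+\chi(\mathbf v)=0$;
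- $\chi$ **detects** the link if it is non-zero on at least one entry of $\mathbf u$ or $\mathbf v$.

**Lemma 4.2.** *Let $Y$ be obtained from a locally indicable complex $X$ by attaching finitely many links, all balanced by $\chi\in H^1(X;\mathbb Z)$. Let $Y_0$ be obtained from $Y$ by deleting some links detected by $\chi$. If $Y_0\in\mathcal X$, then $Y\in\mathcal X$.*

*Proof.* Since $\chi$ balances every link, it extends to a class on $Y$. Restore the deleted links one at a time. By Lemmas 4.1(a) and 3.2(b), each step is an elementary extension of length $2k$. In the cover associated with $\chi$, the traversals of $e$ on either side of an entry with non-zero $\chi$-value lift to different edges. So Lemma 3.4 applies at each step. ∎

The hypothesis $Y_0\in\mathcal X$ does not involve $\chi$. We may therefore use one cohomology class to delete links and a different one to study what remains.

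### 4.2 Simplifying several copies of a factor simultaneously

For a group $H$, let $X_H$ be the complex with one vertex, one edge for each element of $H$, and one 2-cell for each relation of the multiplication table. Thus $\pi_1X_H=H$, and a subgroup $H'\le H$ gives an injective subcomplex $X_{H'}\subseteq X_H$.

Suppose we are given:

- a subgroup $H\le A$ and a family $(\mathbf a_i)_{i\in I}$ of tuples of type $\mathbf a$ in $H$;
- a finite set $J$;
- a locally indicable complex $Z$ with tuples $\mathbf v_{ij}$ of type $\mathbf b$, each based at some vertex, for $(i,j)\in I\times J$.

Take the disjoint union of $Z$ and copies $X_H^j$ of $X_H$, one for each $j\in J$. For every $(i,j)$, attach a link from the tuple $\mathbf a_i$ in $X_H^j$ to $\mathbf v_{ij}$. Denote the result by $Z[H,I]$, suppressing the other data.

**Lemma 4.3.** *Suppose that an epimorphism $\phi:H\to\mathbb Z$ kills every entry of every $\mathbf a_i$. Choose $\tau\in H$ with $\phi(\tau)=1$. Put $\widehat Z=Z\times\mathbb Z$, and for $(i,s)\in I\times\mathbb Z$ and $j\in J$ put*
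$$\mathbf a_{(i,s)}=\tau^s\mathbf a_i\tau^{-s},\qquad \mathbf v_{(i,s),j}=\mathbf v_{ij}\times\{s\}.$$
*Suppose that $\widehat Z[H',I']\in\mathcal X$ whenever $I'\subseteq I\times\mathbb Z$ is finite and $H'\le\ker\phi$ is a finitely generated subgroup containing the tuples indexed by $I'$. Then $Z[H,I]\in\mathcal X$.*

*Proof.* Assign the value $\phi(h)$ to the edge $h$ of each $X_H^j$, and the value $0$ to all other edges. This is a cocycle on $Z[H,I]$. The associated $\mathbb Z$-cover consists of:

- the complex $\widehat Z$;
- for each $j$, a connected cover $\widehat X_H^j$, with vertex set $\mathbb Z$ and fundamental group $\ker\phi$ at the vertex $0$;
- for each $(i,j,s)$, a link from the lift of $\mathbf a_i$ at the vertex $s$ of $\widehat X_H^j$ to $\mathbf v_{ij}\times\{s\}$.

Slide the initial vertex of each such link from $s$ to $0$, backwards along the lift of $\tau^s$. Its first tuple becomes $\tau^s\mathbf a_i\tau^{-s}$. By van Kampen's theorem, the components of the cover have the same fundamental groups as those of $\widehat Z[\ker\phi,I\times\mathbb Z]$.

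This last complex is the directed union of the subcomplexes $\widehat Z[H',I']$, which are injective by Lemma 4.1(b). So the cover lies in $\mathcal X$, and hence so does $Z[H,I]$. ∎

The same statement and proof hold with the roles of $A$ and $B$ interchanged. One then slides the terminal vertices of the links.

We can now carry out the first transfinite induction.

**Proposition 4.4.** *Let $J$ be a finite set, and let $q_j$, for $j\in J$, be non-zero integers. In the construction above, suppose that $(H,I)$ is a marked subgroup of $A$, that $Z\in\mathcal X$, and that there are classes $\psi_i\in H^1(Z;\mathbb Z)$, for $i\in I$, with*
$$\psi_i(\mathbf v_{i'j})=\delta_{ii'}\,q_j\qquad(i,i'\in I,\ j\in J).\tag{3}$$
*Then $Z[H,I]\in\mathcal X$.*

*Proof.* We use induction on the rank of $(H,I)$, simultaneously for all choices of $Z$, $\mathbf v_{ij}$ and $\psi_i$. If $I=\emptyset$, there are no links and the assertion is clear. Otherwise, let $\phi:H\to\mathbb Z$ be reducing.

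Define a class $\chi$ on $Z\sqcup\bigsqcup_jX_H^j$ by
$$\chi|_{X_H^j}=q_j\phi,\qquad \chi|_Z=-\sum_{i\in I}\phi(\mathbf a_i)\,\psi_i .$$
It balances the link $(i,j)$, because by (3) the relevant sum is $q_j\phi(\mathbf a_i)-\phi(\mathbf a_i)q_j=0$.

Let $I_0$ be the set of $i\in I$ such that $\phi$ kills every entry of $\mathbf a_i$. Since every $q_j$ is non-zero, $\chi$ detects all links $(i,j)$ with $i\notin I_0$. By Lemma 4.2, it suffices to show that $Z[H,I_0]\in\mathcal X$.

Apply Lemma 4.3 to $Z[H,I_0]$. Each pair $(H',I')$ occurring there is a $\phi$-child of $(H,I)$, so it has smaller rank. Also $\widehat Z\in\mathcal X$. Let $\psi_{(i,s)}\in H^1(\widehat Z;\mathbb Z)$ be $\psi_i$ on $Z\times\{s\}$ and zero elsewhere. These classes satisfy (3) for the tuples $\mathbf v_{(i,s),j}$. By induction $\widehat Z[H',I']\in\mathcal X$, as required. ∎

### 4.3 Grids

Let $(H,I)$ be a marked subgroup of $A$, with tuples $\mathbf a_i$. Let $(K,J)$ be a marked subgroup of $B$, with tuples $\mathbf b_j$. The **grid** $\Gamma(H,I;K,J)$ is obtained from
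$$\bigsqcup_{j\in J}X_H^j\ \sqcup\ \bigsqcup_{i\in I}X_K^i$$
by attaching, for every $(i,j)\in I\times J$, a link from $\mathbf a_i$ in $X_H^j$ to $\mathbf b_j$ in $X_K^i$. Thus the copies of each factor are indexed by the marked tuples of the other factor.

**Proposition 4.5.** *Every grid lies in $\mathcal X$.*

*Proof.* Fix $(H,I)$ and use induction on the rank of $(K,J)$. The case $J=\emptyset$ is clear. Otherwise, let $\psi:K\to\mathbb Z$ be reducing. Put $q_j=\psi(\mathbf b_j)$ and
$$J_0=\{j\in J:q_j=0\},\qquad J_1=J\setminus J_0 .$$
Let $J_{00}\subseteq J_0$ be the set of $j$ such that $\psi$ kills every entry of $\mathbf b_j$.

*Step 1: $\Gamma(H,I;K,J_{00})\in\mathcal X$.*

Apply Lemma 4.3 with the roles of $A$ and $B$ interchanged, using $\psi$ and the complex $\bigsqcup_{j\in J_{00}}X_H^j$. Each complex in the hypothesis of that lemma is the disjoint union of some copies of $X_H$ and a grid $\Gamma(H,I;K',J')$. Here $J'\subseteq J_{00}\times\mathbb Z$, and $(K',J')$ is a $\psi$-child of $(K,J)$. These grids lie in $\mathcal X$ by induction.

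*Step 2: $Z:=\Gamma(H,I;K,J_0)\in\mathcal X$.*

Take the class that is $\psi$ on every $X_K^i$ and zero on every $X_H^j$. It balances all links of $Z$, because $q_j=0$ for $j\in J_0$. It detects the links with $j\in J_0\setminus J_{00}$. Deleting those links leaves the complex of Step 1 together with isolated copies of $X_H$. So Lemma 4.2 applies.

*Step 3: $\Gamma(H,I;K,J)\in\mathcal X$.*

For $i\in I$ and $j\in J_1$, let $\mathbf v_{ij}$ be the tuple $\mathbf b_j$ in $X_K^i\subseteq Z$. It has type $\mathbf b$ in $Z$ by Lemma 4.1(a). With these tuples and the index set $J_1$, we have
$$\Gamma(H,I;K,J)=Z[H,I].$$

For each $i\in I$, take the class that is $\psi$ on $X_K^i$, and zero on the other copies of $X_K$ and on all $X_H^j$ with $j\in J_0$. It balances every link of $Z$, so it extends to a class $\psi_i\in H^1(Z;\mathbb Z)$. For $j\in J_1$ we have $\psi_i(\mathbf v_{i'j})=\delta_{ii'}q_j$ and $q_j\ne0$. Proposition 4.4 completes the proof. ∎

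**Proof of Theorem C.** In Proposition 4.5, take $I$ and $J$ to be singletons, with tuples $\mathbf a$ and $\mathbf b$. Then $(H*K)/\langle\!\langle w\rangle\!\rangle\in\mathcal X$ for all finitely generated $H\le A$ and $K\le B$ containing the letters of $w$. By Lemma 4.1(b), these groups embed in $(A*B)/\langle\!\langle w\rangle\!\rangle$, which is their directed union.

Hence E(k) implies P(k). Together with Lemma 3.3, this proves (2). Since E(1) holds, E(k) and P(k) hold for all $k$. ∎

## 5. Proof of Theorem A

Free groups need no argument. So let $G=\langle S\mid w^m\rangle$, where $m\ge1$ and $w\ne1$ is cyclically reduced and not a proper power. Recall that $G$ is torsion-free exactly when $m=1$.

Let $X$ be the presentation complex of $\overline G=\langle S\mid w\rangle$, and let $e$ be an edge occurring in $w$. Then $X$ is an elementary extension of the bouquet formed by the other edges. Taking $\mathcal X=\mathcal C$ in the statements E(k), we obtain $\overline G\in\mathcal C$. Since $[H,H]\le D(H)$, Lemma 2.1 now proves Theorem A for $m=1$.

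Let $m\ge2$, and let $H_n\le G$ be finitely generated subgroups with $H_{n+1}\le[H_n,H_n]$. By passing to a free factor containing $H_0$, we may assume that $S$ is finite. We use two known results.

- Finitely generated subgroups of one-relator groups with torsion are finitely presented (Louder–Wilton [LW], and independently Wise).
- No non-empty proper subword of a cyclic permutation of $w$ is trivial in $\overline G$ (Weinbaum [We]).

**A tower.** For a complex $Y$, let $Y^{(m)}$ be obtained by replacing the attaching loop of every 2-cell by its $m$-th power. If $\widehat Y\to Y$ is a regular cover, then so is $\widehat Y^{(m)}\to Y^{(m)}$, with the same deck group.

We construct finite connected complexes $Y_n$ and embeddings $H_n\hookrightarrow\pi_1Y_n^{(m)}$, starting with $Y_0=X$. Given $Y_n$, let $\widehat Y_n$ be the cover corresponding to $D(\pi_1Y_n)$. Its deck group is free abelian, so $H_{n+1}$ embeds in $\pi_1\widehat Y_n^{(m)}$. Since $H_{n+1}$ is finitely presented, this embedding factors through $\pi_1Y_{n+1}^{(m)}$ for some finite connected subcomplex $Y_{n+1}\subseteq\widehat Y_n$. The resulting map $H_{n+1}\to\pi_1Y_{n+1}^{(m)}$ is necessarily injective.

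**The attaching loops eventually become simple.** Suppose that every $Y_n$ has a 2-cell whose boundary visits some vertex at two different cyclic positions. For each $n$ there are finitely many such cells and pairs of positions, and they project to such data in $Y_{n-1}$.

König's lemma then gives compatible vertices $y_n\in Y_n$ and a fixed non-empty proper cyclic subword $u$ of $w$ that labels a loop at every $y_n$. The images of the groups $\pi_1(Y_n,y_n)$ in $\overline G$ form a chain, and each contains $u$. By Weinbaum's theorem $u\neq1$ in $\overline G$, contradicting $\overline G\in\mathcal W$.

So we can fix $n$ such that no attaching loop in $Y_n$ repeats a vertex. Since $w$ is cyclically reduced, no attaching loop repeats an edge either.

**An ordering.** We use Howie's observation that staggerings lift through towers. We claim that the edges of each $Y_r$ lying over $e$ can be totally ordered so that distinct 2-cells have distinct greatest edges.

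This is trivial for $Y_0$. Given such an order on $Y_r$, choose a translation-invariant total order on the deck group of $\widehat Y_r$, and choose one lift of each edge. Order the lifted edges first by their images and then by their deck coordinates. The greatest edge of a lifted 2-cell lies over the greatest edge of its image, and it depends equivariantly on the cell. So distinct 2-cells of $\widehat Y_r$ have distinct greatest edges. Restricting to $Y_{r+1}$ proves the claim.

**Conclusion.** If $Y_n$ has 2-cells, take the one whose greatest edge $f$ is largest. The edge $f$ occurs exactly once in the boundary of this cell and occurs in no other boundary. Removing the cell and $f$ leaves a connected complex $Y'$, and a Tietze transformation gives
$$\pi_1Y_n^{(m)}\cong\pi_1(Y')^{(m)}*\mathbb Z/m .$$
Repeating this shows that $\pi_1Y_n^{(m)}$ is a free product of cyclic groups. Its commutator subgroup is free by Kurosh's theorem, and it contains a copy of $H_{n+1}$. So $H_{n+1}$ and all later terms are free.

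Finally, suppose that $G\notin\mathcal C^+$. Then some finitely generated $H_0\le G$ is not in $\mathcal C^+$. Since $H_0/[H_0,H_0]$ is polycyclic, $[H_0,H_0]$ is not in $\mathcal C^+$ either. Iterating gives a sequence $(H_n)$ as above with no free term, a contradiction. ∎

## 6. Proof of Corollary B

Consider a property of countable groups that holds for countable free groups and is preserved by increasing unions and by extensions with cyclic quotient. The argument in the last paragraph of Section 5 shows that every countable one-relator group has this property. By Lemma 2.1, so does every countable group in $\mathcal C$. It remains to recall the relevant permanence results, all of which are known.

**Part 1.** Free groups have the Haagerup property [Ha]. It is preserved by increasing unions and by extensions with amenable quotient [CCJJV, §6.1].

**Parts 2 and 3.** A discrete group is weakly amenable with constant $1$ exactly when its reduced C\*-algebra has the completely contractive approximation property. Free groups have this property [BO, §12.3]. The full C\*-algebras of countable free groups have the lifting property by a theorem of Kirchberg [BO, §13.1].

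Both properties pass to matrix algebras. They also pass to a separable unital C\*-algebra whose identity map is a point-norm limit of maps that factor, by unital completely positive (ucp) maps, through algebras with the property. For the approximation property this is immediate. For the lifting property it follows from Arveson's theorem that the liftable maps on a separable algebra are point-norm closed [BO, Appendix C].

For an increasing union of groups, the canonical conditional expectations provide such factorisations.

Now let $G/N$ be cyclic. Choose a set-theoretic section $\sigma:G/N\to G$ and a non-empty finite set $F\subseteq G/N$. For either the full or the reduced algebras, define maps $C^*_{(r)}(G)\xrightarrow{\Phi} M_F(\mathbb C)\otimes C^*_{(r)}(N)\xrightarrow{\Psi}C^*_{(r)}(G)$ by
$$\Phi(u_g)=\sum_{x\in F\cap g^{-1}F}E_{gx,x}\otimes u_{\sigma(gx)^{-1}g\sigma(x)},\qquad \Psi(E_{x,y}\otimes c)=\frac1{|F|}\,u_{\sigma(x)}\,c\,u_{\sigma(y)}^* .$$
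The map $\Phi$ is a compression of an induced representation, and $\Psi$ has the form $V(\cdot)V^*$ for a row $V$ with $VV^*=1$. So both are ucp. Moreover,
$$\Psi\Phi(u_g)=\frac{|F\cap g^{-1}F|}{|F|}\,u_g .$$
Letting $F$ run through a Følner sequence gives the required factorisations.

**Part 4.** A locally indicable group $G$ is *Lewin* if every crossed product $E*G$ with a division ring $E$ has a Hughes-free division ring of fractions that is universal in Cohn's sense. Jaikin-Zapirain [J, Theorem 3.7] proved the following:

- free groups are Lewin;
- a group is Lewin if and only if all its finitely generated subgroups are;
- a group is Lewin if it has a normal Lewin subgroup with amenable, locally indicable quotient.

Hence every group in $\mathcal C$ is Lewin, and Theorem A applies. ∎

### Brodskiĭ's quasivariety

Theorem A also sharpens the results from which we started. Every quasivariety is closed under (U). If it is also closed under (Z), then it is closed under extensions with torsion-free abelian quotient. It therefore contains the free solvable groups, hence the free groups, and hence all of $\mathcal C$. So in Brodskiĭ's theorem on torsion-free one-relator groups, closure under all extensions can be replaced by closure under extensions with quotient $\mathbb Z$.

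Moreover, the self-embeddings behind Boß's examples occur in one-relator groups only for free subgroups. Suppose that $H$ is a finitely generated subgroup of a one-relator group and that $\theta:H\to[H,H]$ is an injective homomorphism. Applying Theorem A to $H_n=\theta^n(H)$ shows that $H$ is free.
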